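# The Landau–Pomeranchuk formula for the 3D Fermi gas: the highly polarized regime at fixed coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a spin $1/2$ Fermi gas whose minority density $\rho$ tends to zero, the Landau–Pomeranchuk formula predicts the ground state energy density
$$e=e_0+E_{\rm p}\,\rho+\frac{3}{5}\,\frac{(6\pi^2)^{2/3}}{m^*}\,\rho^{5/3}+o(\rho^{5/3}),$$
where $E_{\rm p}$ and $m^*$ are the exact energy and effective mass of one impurity in the majority Fermi sea. We prove this formula in the thermodynamic limit for every repulsive interaction of finite range $R$ between opposite spins, including hard spheres. The coupling $k_FR$ is small but fixed. We also prove that the rescaled momentum distribution of the minority converges to a Fermi step whose height is the quasi-particle weight of one impurity.

## 1. Introduction

In 1957 Huang and Yang [12] computed three terms of the ground state energy of a dilute Fermi gas of hard spheres. Lieb, Seiringer and Solovej [16] proved the first two. Chen, Wu and Zhang [4] obtained the third in the Gross–Pitaevskii regime. Giacomelli, Hainzl, Nam and Seiringer [8, 9] obtained it in the thermodynamic limit for square integrable potentials. The momentum distribution of the associated trial state is studied in [1].

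Behind these expansions stands Landau's claim that an interacting Fermi gas behaves like an ideal gas of quasi-particles. The expansions cannot establish it, because their errors are powers of the coupling and do not vanish when the coupling is fixed.

The claim becomes an exact prediction about the ground state at high polarization. Each minority particle is dressed by the majority Fermi sea and becomes a *Fermi polaron*, and the polarons should fill a Fermi ball of their own. The resulting formula goes back to Landau and Pomeranchuk [14]. For Fermi gases it was proposed in [17], analysed diagrammatically by Mora and Chevy [18], and observed in [20]. Bishop [2] expanded the polaron parameters for hard spheres. Rigorous results on one impurity include [11, 19]. We know of no proof of the formula for a positive density of impurities, and we give one here.

On the torus $\Lambda_L$ of side $L$ consider
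$$H=-\sum_{i=1}^{N_\uparrow}\Delta_{x_i}-\sum_{j=1}^{N_\downarrow}\Delta_{y_j}+\sum_{i,j}v(x_i-y_j),$$
acting on functions antisymmetric in the $x_i$ and in the $y_j$. The potential $v:\mathbb R^3\to[0,\infty]$ is measurable and radial, and vanishes for $|x|>R$. The operator is defined by its quadratic form. On Fock space put $\mathcal K=H-\mu_\uparrow N_\uparrow-\mu_\downarrow N_\downarrow$ and $T=e^{-\mathcal K}$.

Let $e(\rho_\uparrow,\rho_\downarrow)$ be the ground state energy density in the thermodynamic limit, and let $P(\mu_\uparrow,\mu_\downarrow)=-\lim L^{-3}\inf\operatorname{spec}\mathcal K$ be the pressure. These are convex functions and Legendre transforms of each other [21, 22].

We choose the unit of length so that the majority Fermi momentum is $1$. Then $\rho_\uparrow=\rho_F:=1/(6\pi^2)$, and $R$ stands for $k_FR$. The Green function of one impurity is
$$G(t,p)=\lim_{\beta=L\to\infty}\frac{\operatorname{Tr}_0\big[T^{\beta-t}a_{p_L,\downarrow}T^t a^*_{p_L,\downarrow}\big]}{\operatorname{Tr}_0T^\beta},\qquad t=0,1,2,\dots\tag{1.1}$$
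Here $\mu_\uparrow=1$, $\mu_\downarrow=0$, $p_L\to p$, $\beta$ is an integer, and $\operatorname{Tr}_0$ is the trace over $N_\downarrow=0$.

**Theorem 1.1.** *There is a universal $R_0>0$ with the following property. For every $v$ as above with $R\le R_0$ there are numbers $E_{\rm p}$, $m^*>0$ and $Z>0$ such that:*

1. *(One impurity.) The limit (1.1) exists for small $p$, and for every $q\in\mathbb R^3$*
$$\lim_{\eta\downarrow0}\ \eta\sum_{t\ge0}e^{(E_{\rm p}-\eta)t}\,G(t,\sqrt\eta\,q)=\frac{Z}{1+q^2/m^*}.\tag{1.2}$$

2. *(Equation of state.) As $\rho\to0$ and $\eta\to0$,*
$$e(\rho_F,\rho)=\frac1{10\pi^2}+E_{\rm p}\rho+\frac35\frac{(6\pi^2)^{2/3}}{m^*}\rho^{5/3}+O\big(\rho^{\frac53+\frac1{150}}\big),\tag{1.3}$$
$$P(1,E_{\rm p}+\eta)=\frac1{15\pi^2}\Big(1+(m^*)^{3/2}\eta_+^{5/2}\Big)+O\big(\eta_+^{\frac52+\frac1{100}}\big).\tag{1.4}$$

3. *(Fermi step.) Let $\Psi_L$ be any normalized ground states with $(N_\uparrow,N_\downarrow)/L^3\to(\rho_F,\rho)$, and let $k=(6\pi^2\rho)^{1/3}$. For $f\in C_c^\infty(\mathbb R^3)$ and small $k$,*
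$$\limsup_{L\to\infty}\Big|\Big(\frac{2\pi}{kL}\Big)^3\sum_p f(p/k)\,\|a_{p,\downarrow}\Psi_L\|^2-Z\int_{|q|<1}f(q)\,dq\Big|\le C_f\,k^{1/100}.\tag{1.5}$$

**Remark 1.2.** Formula (1.2) determines $E_{\rm p}$, $m^*$ and $Z$. Parts 2 and 3 therefore express properties of the gas through exact one-particle data.

**Remark 1.3.** By (1.4) and convexity, the minority density vanishes for $\mu_\downarrow\le E_{\rm p}$ and equals $(m^*\eta)^{3/2}(1+o(1))/(6\pi^2)$ just above. The transition to full polarization is thus continuous, with exponent $3/2$. In particular, the forces mediated by the sea do not bind the polarons into droplets.

**Remark 1.4.** The step in (1.5) differs from that of a free gas. By (1.2), $Z$ is the mass of an atom of the impurity's spectral measure. For hard spheres it is therefore at most the probability that the free sea leaves a ball of radius $R$ empty. This gives $Z\le e^{-2R^3/(9\pi)}<1$.

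**Remark 1.5.** Equal spins do not interact here, as in the cold atom models of [17, 18] but unlike in [4, 9]. We do not reach the term of order $\rho^2$ predicted in [18]. Part 3 concerns the scale $k$ and does not assert a discontinuity at fixed $\rho$, which pairing is expected to smooth out.

### 1.1. Organization of the Paper

We write $\operatorname{Tr}T^\beta$ as a Grassmann integral and evaluate it in three steps. The first resums the short-distance collisions. The second dresses the minority particles. The third integrates the modes near the two Fermi surfaces.

The difficulty is that an accuracy $o(k^5)$ requires resolving the majority Fermi surface down to energies below $k^{5/2}$, with a coupling that does not shrink with $k$. Two facts make this possible.

First, minority particles with momenta much larger than $k$ propagate only forward in time. They form no loops, so they induce no interaction within the majority. This familiar observation is used formally in [18].

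Second, we lower the two cutoffs at different speeds. When the minority momenta are at most $\theta$, the majority energies are at most $\theta^{\gamma}$, and the Fermi sphere is cut into sectors of width $\theta$. For $2<\gamma<5/2$, every effective interaction that can occur then decreases by a power of $\theta$, except the minority self-energy. We take $\gamma=12/5$.

The tools are classical: path expansions for quantum gases [10], polymer expansions [13], determinant bounds [7, 15], and sectors with their norms [5, 6]. For a renormalization analysis of a band edge in one dimension, see [3].

Sections 2–4 contain the formalism and the basic estimates. Section 5 states the three steps as Propositions 5.1–5.3. Section 6 deduces the theorem, and Sections 7–9 prove the propositions.

## 2. Grassmann Formalism for Fermions

### 2.1. Gaussian Expectations

Space-time is $\mathbb Z\times\mathbb R^3$, or the finite volume $\Lambda=\mathbb Z_\beta\times\Lambda_L$ with antiperiodic time. We identify a kernel $f(t,x)$ with its symbol $\sum_t\int e^{i\omega t-ip\cdot x}f(t,x)\,dx$. We write $\|f\|_1$ for the $L^1$ norm of the kernel, and $\int_{\omega,p}=(2\pi)^{-4}\int_{-\pi}^{\pi}d\omega\int dp$.

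A covariance $g=(g^\uparrow,g^\downarrow)$ defines the Gaussian expectation with $\mathbb E_g\,\psi_\sigma(t,x)\bar\psi_\sigma(t',x')=g^\sigma(t-t',x-x')$. We use the standard rules
$$\mathbb E_{g+g'}F=\mathbb E_g\mathbb E_{g'}F(\psi+\psi'),\qquad \mathbb E_g\big[e^{-\langle\bar\psi,\Sigma\psi\rangle}F\big]=\det(1+g\Sigma)\,\mathbb E_{g/(1+g\Sigma)}F.\tag{2.1}$$

### 2.2. Interactions and Their Norms

An *interaction* is a sum $V=\sum_{a+b\ge1}V_{ab}$. The term $V_{ab}$ contains $a$ pairs $\bar\psi_\uparrow\psi_\uparrow$ and $b$ pairs $\bar\psi_\downarrow\psi_\downarrow$, and has an antisymmetric translation invariant kernel. Its fields are called *legs*.

A majority leg may carry a label $\ell$ from a finite set $\mathcal S$. It then stands for the field multiplied by a momentum cutoff $\zeta_\ell$. For unlabelled legs $\zeta=1$.

Let $|V_{ab}|_\sigma$ be the supremum over one leg of spin $\sigma$ of the $L^1$ norm in all other legs, with labels summed. It is zero if there is no such leg. For positive pairs $h=(h_\uparrow,h_\downarrow)$ and $c=(c_\uparrow,c_\downarrow)$ put
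$$N_\sigma(V;h)=\sum_{a,b}h_\uparrow^ah_\downarrow^b\,|V_{ab}|_\sigma,\qquad \|V\|_{h,c}=\max_\sigma\frac{c_\sigma}{h_\sigma}N_\sigma(V;h).$$
A covariance $g$ *has bounds* $(h,c)$ if, for all $\sigma$ and $\ell$,
$$\int_{\omega,p}\zeta_\ell^2|g^\sigma|<h_\sigma,\qquad \sum_{\ell'}\|\zeta_\ell\, g^\sigma\zeta_{\ell'}\|_1<c_\sigma .$$
For finite volume interactions, $V^\Lambda\to V$ means that $V^\Lambda$ minus the periodization of $V$ tends to zero in norm as $\beta,L\to\infty$.

**Lemma 2.1.** *There are absolute constants $\delta_0$ and $C$ such that the following holds. If $g$ has bounds $(h,c)$ and $\|V\|_{16h,c}\le\delta_0$, the cumulant series of $\log\mathbb E_ge^{V(\psi+\cdot)}$ converges. Its sum is a constant $w_0$ per unit volume plus an interaction $W$. Both are analytic in $V$ and $g$, and*
$$\|W\|_{h,c}\le C\|V\|_{16h,c},\qquad |w_0|\le CN_\downarrow(V;16h)+C|\mathcal S|\,N_\uparrow\Big(\sum_aV_{a0};16h\Big).$$
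*If $V^\Lambda\to V$ and the symbol of $g$ is continuous and decays rapidly, then $W^\Lambda\to W$ and $w_0^\Lambda\to w_0$.*

*Proof.* By the tree formula [7, 15], the cumulant of $m$ even monomials equals
$$\sum_{\mathcal T}\pm\prod_{(f,f')\in\mathcal T}g(f,f')\int dP_{\mathcal T}(u)\,\det\big(u_{i(f)}\cdot u_{i(f')}\,g(f,f')\big).$$
Here $\mathcal T$ runs over the sets of $m-1$ contractions that join the monomials into a tree. The measure $P_{\mathcal T}$ is a probability measure on $m$-tuples of unit vectors. The determinant is indexed by the remaining legs, and $i(f)$ is the monomial containing $f$. By Gram's inequality each remaining leg costs at most $\sqrt{h_\sigma}$.

Root the tree at the leg held fixed in the norm. Consider a vertex with $n$ legs, $d$ of which are on the tree or are the root. Its legs can be distributed among the tree, the determinant and the external field in at most $d!\binom nd2^{n-d}\le d!\,3^n$ ways.

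Integrate from the leaves. A vertex joined to its parent by a line of spin $\sigma$ contributes at most $d!\,(c_\sigma/h_\sigma)N_\sigma(V;9h)$. By Cayley's formula, the sum of $\prod_id_i!$ over rooted trees is at most $C^mm!$. The $m$-th term of the series therefore has norm at most $(C\|V\|_{16h,c})^m$. For $w_0$, hold fixed a leg of the first vertex, choosing a minority leg if there is one. Uniform convergence gives analyticity.

The periodized covariance has the same bounds for large $\Lambda$. By continuity in $V$, we may assume that $V^\Lambda$ is the periodization of $V$. Unfold the vertices and the tree lines to infinite space-time. Only the determinant then depends on $\Lambda$, and it converges pointwise and boundedly. ∎

### 2.3. Retarded Interactions

For a monomial, let $(\tau,\mathfrak x)$ be the sum of the space-time positions of its $\bar\psi_\downarrow$ legs minus that of its $\psi_\downarrow$ legs. This quantity adds under products. A contraction with $g^\downarrow(t,x)$ increases it by $(t,x)$.

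Call $V$ *retarded* if its kernels vanish unless $\tau\ge1$. Every term of a retarded interaction has $b\ge1$. If $V$ is retarded and $g^\downarrow$ is supported in $t\ge0$, then in infinite volume $W$ is retarded and $w_0=0$.

## 3. Transfer Operator and A-Priori Estimates

Let $d\nu(\gamma)$ be the measure on Brownian paths of duration one, with generator $\Delta$, Lebesgue distributed starting point, spin $\sigma$ and weight $e^{\mu_\sigma}$. Let $U$ be the time integral of the interaction among a family of paths. Define
$$\Phi(\gamma_1,\dots,\gamma_n)=\sum_{A\subset\{1,\dots,n\}}(-1)^{n-|A|}e^{-U(\gamma_A)},$$
$$S_t=\sum_{n\ge0}\frac1{n!}\int\Phi\prod_{i=1}^n d\nu(\gamma_i)\,\bar\psi_{\sigma_i}(t+1,\gamma_i(1))\,\psi_{\sigma_i}(t,\gamma_i(0)).$$
By the Feynman–Kac formula, the Grassmann symbol of $T$ is $\exp\langle\bar\psi_{t+1},e^{\Delta+\mu}\psi_t\rangle\,S_t$.

We shall open small gaps at both Fermi surfaces. Take smooth compactly supported real functions $\varphi_\downarrow=\varphi$ and $\Delta_\sigma\ge0$ of $p$, bounded by $1$ in modulus. Put $\varphi_\uparrow=0$, and take real dispersions $\xi_\sigma(p)$. With $D_\xi=1-e^{i\omega-\xi}$, set
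$$Q_\sigma=e^{\varphi_\sigma}-1+\frac{\Delta_\sigma^2}{\overline{D_{\xi_\sigma}}},\qquad C^\sigma=\frac1{D_{p^2-\mu_\sigma}+Q_\sigma},$$
$$\mathcal Z=\prod_{\sigma,\omega,p}\frac{e^{-\varphi_\sigma}}{C^\sigma}\cdot\mathbb E_{C-1}\,\mathbb E_1\prod_tS_t(\psi+\psi').\tag{3.1}$$
The expectation $\mathbb E_1$ has the identity as its covariance.

**Lemma 3.1.** *We have $\mathcal Z>0$ and*
$$\big|\log\mathcal Z-\log\operatorname{Tr}(e^{-d\Gamma(\varphi)}T)^\beta\big|\le C\beta\sum_{\sigma,p}\Delta_\sigma(p).$$

*Proof.* For each $(\sigma,p)$ with $\Delta_\sigma(p)\ne0$, add a free fermion mode of energy $-\xi_\sigma(p)$. Call the enlarged transfer operator $T'$. Let $m$ be the one-particle operator with
$$m^{-1}=\begin{pmatrix}e^{\varphi_\sigma}+\Delta_\sigma^2&\Delta_\sigma\\ \Delta_\sigma&1\end{pmatrix}$$
on these pairs of modes, and $m=e^{-\varphi_\sigma}$ on the other modes.

Write $\operatorname{Tr}(\Gamma(m)T')^\beta$ with coherent states and integrate out the added modes. The Schur complement is
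$$e^{\varphi_\sigma}+\Delta_\sigma^2-\frac{\Delta_\sigma^2}{1-e^{i\omega+\xi_\sigma}}=1+Q_\sigma.$$
Hence the trace equals $\mathcal Z$ times the free partition function of the added modes.

This computation is exact with finitely many Fourier modes. The mode cutoff can be removed for two reasons. The $n$-particle part of $S_t$ has trace norm at most $(CL^3)^n/n!$, as shown in Section 7, and the symbol of $C-1$ is summable.

Finally, each $2\times2$ block of $m$ lies between $(1+C\Delta_\sigma)^{\pm1}$ times its value at $\Delta_\sigma=0$. Both $\Gamma$ and the trace are monotone, which gives the estimate. ∎

Let $P^\varphi$ denote any limit point of $(\beta L^3)^{-1}\log\operatorname{Tr}(e^{-d\Gamma(\varphi)}T)^\beta$ as $\beta\to\infty$ and then $L\to\infty$. Thus $P^0=P$.

**Lemma 3.2.** *If $\mathcal K\Psi=E\Psi$ and $\|\Psi\|=1$, then*
$$-E-\langle\Psi,d\Gamma(\varphi)\Psi\rangle\le\lim_{\beta\to\infty}\beta^{-1}\log\operatorname{Tr}(e^{-d\Gamma(\varphi)}T)^\beta .$$

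*Proof.* The right side is $\log\|T^{1/2}e^{-d\Gamma(\varphi)}T^{1/2}\|$. Test with $\Psi$ and use Jensen's inequality. ∎

## 4. Scales of the Renormalizations

### 4.1. Covariances

Let $\mu_\uparrow\in[\frac12,2]$ and $\xi=\xi_\uparrow=p^2-\mu_\uparrow$. Fix a smooth even function $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. For a large number $M$ put
$$\theta_j=M^{-j},\qquad s_j=\theta_j^{2.4},\qquad \chi_j=\chi(|p|/\theta_j),\qquad u_j=\chi(\xi/s_j),\qquad\kappa=\tfrac1{20}.$$
The majority covariances are
$$g_0^\uparrow=\frac{1-u_1}{D_\xi}-1,\qquad g_j^\uparrow=\frac{u_j-u_{j+1}}{D_\xi}\quad(j\ge1).$$

The constants introduced below are fixed in the order $M$, $K$, $h_0$, $c_0$, $\varepsilon$, $R_0$. Those hidden in $\lesssim$ and $O(\cdot)$ may depend on the first four, and on $f$ and $q$ in Theorem 1.1. They never depend on the scale or on $\varepsilon$.

**Lemma 4.1.** *Let $f$ vanish for $p$ outside a set of measure $B$. Suppose that, in some orthonormal frame,*
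$$|\partial_\omega^a\partial_p^\alpha f|\le \vartheta^{-a}\,l^{-\alpha}(\vartheta+|\omega|)^{-1}\qquad(a\le1,\ |\alpha|\le2),$$
*where $\vartheta\le1$ and $l=(l_1,l_2,l_3)$. Then $\|f\|_1\lesssim\vartheta^{-1}(B/l_1l_2l_3)^{1/2}$.*

*Proof.* Apply Cauchy–Schwarz with the weight $(1+\vartheta|t|)(1+\sum_il_i^2x_i^2)$, and then Plancherel's theorem. ∎

A *shell symbol of scale $s$* is one of the following:

- $(\chi(\xi/s)-\chi(\xi/s'))/D_\xi$, with $s'\le s\lesssim s'$;
- $\chi(\xi/s)\,C^\uparrow$, with $\Delta_\uparrow=d\chi(\xi/d)$ and $s=2d$.

In the second case $C^\uparrow=\overline{D_\xi}/(|D_\xi|^2+\Delta_\uparrow^2)$.

**Lemma 4.2.** *A shell symbol of scale $s$ is a sum of pieces with bounded overlap. Each piece has momentum support of diameter $O(\sqrt s)$ and satisfies $\|\cdot\|_1\lesssim1/s$. For $\theta\ge\sqrt s$, at most $O(\theta^2/s)$ pieces meet a ball of radius $4\theta$.*

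*Proof.* Use a smooth partition of unity in $p/|p|$ of aperture $\sqrt s$. Each piece lies in a box with sides of order $(\sqrt s,\sqrt s,s)$. On this box every derivative of $\xi$, multiplied by the corresponding sides, is $O(s)$. Moreover $|D_\xi|\gtrsim s+|\omega|$ in the first case, and $|D_\xi|+\Delta_\uparrow\gtrsim s+|\omega|$ in the second. Apply Lemma 4.1. ∎

### 4.2. Sectors

For $j\ge1$ let
$$\mathcal S_j=\{\ell\in\theta_j\mathbb Z^3:\ \big||\ell|-\sqrt{\mu_\uparrow}\big|\le3\theta_j\},\qquad \zeta_\ell=\chi\big(|p-\ell|/2\theta_j\big).$$
An interaction is *on scale $j$* if its minority legs have momenta $|p|\le4\theta_j$, and each majority leg has a label $\ell\in\mathcal S_j$ and momentum $|p-\ell|\le2\theta_j$. The factors $\zeta_\ell$ then have no effect. Gaussian integration preserves these conditions. Put
$$h_j=K(\theta_j^{4.1},\theta_j^{2.9}),\qquad c_j=K(\theta_j^{-2.8},\theta_j^{-2}),\qquad \|V\|_j=\|V\|_{16h_j,c_j}.\tag{4.1}$$
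By Lemma 4.2,
$$\int_{\omega,p}\zeta_\ell^2|g_j^\uparrow|\lesssim\theta_j^2s_j\log\frac1{s_j},\qquad \sum_{\ell'}\|\zeta_\ell\, g_j^\uparrow\zeta_{\ell'}\|_1\lesssim\frac{\theta_j^2}{s_j^2}=\theta_j^{-2.8}.$$
So $2g_j^\uparrow$ has the bounds (4.1) for large $K$.

The *refinement* $\mathcal R$ passes from scale $j$ to scale $j+1$. Take a smooth $\phi$ supported in $[-1,1]^3$ whose integer translates sum to one. Multiply each majority leg by $\phi((p-\ell')/\theta_{j+1})$, where $\ell'\in\mathcal S_{j+1}$ is its new label, and sum over the old labels. Multiply each minority leg by $\chi(|p|/2\theta_{j+1})$. This leaves the interaction unchanged on fields whose momenta lie in the supports of $u_{j+1}$ and $\chi_{j+1}$.

**Lemma 4.3.** *For large $M$, the map $\mathcal R$ is bounded. If $W$ has no terms with $b=0$ and no term $W_{01}$, then*
$$\|\mathcal RW\|_{j+1}\le CM^{-1/10}\|W\|_{h_j,c_j},$$
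*with an absolute constant $C$.*

*Proof.* Each multiplier has a kernel of $L^1$ norm at most $C$. An old label is compatible with at most $CM^2$ new labels, and a new label with at most $C$ old ones.

If $a\ge1$, momentum conservation determines one of the summed new labels from the others, up to a distance $C(a+b)\theta_{j+1}$. That label has at most $C(a+b)^3$ values. Hence
$$|(\mathcal RW)_{ab}|_\downarrow\le C^{a+b}M^{4a-2}|W_{ab}|_\downarrow,\qquad |(\mathcal RW)_{ab}|_\uparrow\le C^{a+b}M^{4a-4}|W_{ab}|_\uparrow .$$
For $a=0$ the factor is $C^b$.

After including the change of the weights (4.1), each term of the norm is multiplied by at most $C^{a+b}M^{\delta}$, with $\delta$ as follows.

| Fixed leg | Range | $\delta$ |
|---|---|---|
| $\uparrow$ | $a\ge1$ | $2.8-4.1(a-1)-2.9b+(4a-4)=-0.1a-2.9(b-1)$ |
| $\downarrow$ | $a,b\ge1$ | $2-4.1a-2.9(b-1)+(4a-2)=-0.1a-2.9(b-1)$ |
| $\downarrow$ | $a=0$ | $2-2.9(b-1)$ |

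In every case $\delta\le3-(a+b)/20$, which gives boundedness. For the terms allowed in the second claim, $\delta\le-(a+b)/20$ and $a+b\ge2$. ∎

Fix $M$ so that $CM^{-1/10}$, multiplied by the constant of Lemma 2.1, is at most $M^{-\kappa}$.

On scale $0$ there are no labels and no support conditions. Refinement to scale $1$ costs at most $(CM^4)^{a+b}$. We take $h_0$, and then $c_0$, so large that Lemma 4.3 also holds for $j=0$, and that twice each scale $0$ covariance used below has bounds $(h_0,c_0)$.

## 5. Effective Interactions and Main Propositions

### 5.1. Ultraviolet Renormalization

**Proposition 5.1.** *For every $\varepsilon>0$ there is $R_0>0$ such that, for $R\le R_0$ and complex fugacities $|e^{\mu_\sigma}|\le10$,*
$$\mathbb E_1\prod_tS_t(\psi+\cdot)=\exp\big(o(\beta L^3)+V_0^\Lambda\big),\qquad V_0^\Lambda\to V_0 .$$
*The interaction $V_0$ is retarded, $O(3)$ invariant and analytic in the fugacities. It is real when they are real. It depends on $\mu_\downarrow$ only through the factor $e^{\mu_\downarrow\tau}$, and $\|(1+|\mathfrak x|)^3V_0\|_0\le\varepsilon/2$.*

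The proof is in Section 7.

### 5.2. Polaron Renormalization

Write $z=e^{\mu_\downarrow+i\omega}$. Given $V_j$ and $g_j=(g_j^\uparrow,g_j^\downarrow)$, let $W_j$ be the interaction produced by Lemma 2.1. Write $(W_j)_{01}=-\langle\bar\psi_\downarrow,\tilde\Sigma_j\psi_\downarrow\rangle$, and define recursively
$$\Sigma_j=\chi_{j+1}\tilde\Sigma_j,\qquad \Omega_j=1-ze^{-p^2}+\sum_{i<j}\Sigma_i,\qquad V_{j+1}=\mathcal R\big(W_j-(W_j)_{01}\big),$$
$$g_0^\downarrow=\frac{1-\chi_1}{\Omega_0}-1,\qquad g_j^\downarrow=\frac{\chi_j-\chi_{j+1}}{\Omega_j}\quad(j\ge1).$$

**Proposition 5.2.** *Let $\varepsilon$ be small. There are real numbers $z_*=e^{E_{\rm p}}$, $m^*$ and $Z$, each equal to $1+O(\varepsilon)$, and radii $r_J$ with $r_J-z_*\asymp\theta_J^2$. For $J\ge1$ and $e^{\mu_\downarrow}\le r_J$ the following hold.*

*(i) $V_J$ is well defined and retarded, and $\|V_J\|_J\le\varepsilon\theta_J^\kappa$.*

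*(ii) $\Omega_J$ is a function of $(z,p)$. It is analytic for $|z|\le r_J$, real for real $z$, and equal to $1$ at $z=0$. It has no zeros in this disc if $|p|\ge2\theta_J$. For $|p|\le2\theta_J$,*
$$\Omega_J=\frac1Z\Big(1-\frac z{z_*}+\frac{p^2}{m^*}\Big)+O\Big(\theta_J^{2+\kappa}+\big(\theta_J^2+\varepsilon|z-z_*|^{\kappa/2}\big)|z-z_*|\Big),\tag{5.1}$$
$$|\partial_z\Omega_J+1|\lesssim\varepsilon+\theta_J^2,\qquad |\partial_z^a\partial_p^\alpha\Omega_J|\lesssim\theta_J^{2-2a-|\alpha|},\tag{5.2}$$
*where $a\le1$, $|\alpha|\le2$ and $a+|\alpha|\ge1$.*

*(iii) If $\Delta_\uparrow$ is supported in $\{u_J=1\}$ and $Q_\downarrow$ in $\{\chi_J=1\}$, then*
$$\mathcal Z=e^{o(\beta L^3)}\prod_{\omega,p}\frac{e^{-\varphi}(\Omega_J+Q_\downarrow)}{C^\uparrow}\cdot\mathbb E_{(u_JC^\uparrow,\ \Gamma_J)}\,e^{V_J^\Lambda},\tag{5.3}$$
*where $\Gamma_J=\chi_J/(\Omega_J+Q_\downarrow)$ and $V_J^\Lambda\to V_J$.*

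*(iv) As functions of $\mu_\uparrow$, $E_{\rm p}$ and $m^*$ are Hölder continuous with exponents $5/6$ and $1/48$ respectively.*

The proof is in Section 8.

### 5.3. Infrared Integration

**Proposition 5.3.** *Part 1 of Theorem 1.1 holds with the constants of Proposition 5.2. Moreover, let $f\in C_c^\infty$ be real, let $\eta>0$ and $|\lambda|$ be small, and put*
$$k=\sqrt{m^*\eta},\qquad \varphi(p)=\lambda k^2f(p/k),\qquad \xi_\downarrow(p)=\frac{p^2}{m^*}-\eta+Z\varphi(p).$$
*Then, uniformly in $\mu_\uparrow\in[\frac12,2]$ and $\lambda$,*
$$P^\varphi(\mu_\uparrow,E_{\rm p}+\eta)=\frac{\mu_\uparrow^{5/2}}{15\pi^2}+\int(-\xi_\downarrow(p))_+\frac{dp}{(2\pi)^3}+O(k^{5.02}).\tag{5.4}$$

The proof is in Section 9.

## 6. Proof of the Main Theorem

### 6.1. The Pressure

Take $\lambda=0$ in (5.4). For small $\eta>0$ this gives
$$P(\mu,E_{\rm p}(\mu)+\eta)=\frac{\mu^{5/2}+m^*(\mu)^{3/2}\eta_+^{5/2}}{15\pi^2}+O(\eta_+^{2.51}).\tag{6.1}$$
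The pressure increases with $\mu_\downarrow$ and is at least $\mu^{5/2}/(15\pi^2)$. Hence (6.1) also holds for all $\eta\le0$, which proves (1.4).

### 6.2. The Ground State Energy

The energy $e(\rho_F,\rho)$ is the supremum of the concave function $\mu\rho_F+\mu'\rho-P(\mu,\mu')$. Consider a small fixed square centred at $(1,E_{\rm p}(1))$. By (6.1), for small $\rho$ the function is smaller on the boundary of this square than at its centre. The supremum may therefore be taken over the square.

Let $k=(6\pi^2\rho)^{1/3}$. Maximizing over $\mu'$ by means of (6.1) gives at most
$$\mu\rho_F-\frac{\mu^{5/2}}{15\pi^2}+E_{\rm p}(\mu)\rho+\frac{k^5}{10\pi^2m^*(\mu)}+O(k^{5.02}),$$
with equality for $\mu=1$. This proves the lower bound in (1.3).

For $\mu=1+\delta$, Proposition 5.2(iv) shows that the explicit terms exceed their value at $\mu=1$ by at most
$$Ck^3|\delta|^{5/6}+Ck^5|\delta|^{1/48}-c\delta^2\lesssim k^{36/7}+k^{96/19}\lesssim k^{5.02}.$$
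This proves the upper bound.

### 6.3. The Momentum Distribution

We may assume that $f$ is real. Take $\mu_\uparrow=1$ and $\eta=k^2/m^*$. Each $\Psi_L$ is an eigenvector of $\mathcal K$. By (1.3) its eigenvalue per unit volume tends to
$$-\frac{1+k^5/m^*}{15\pi^2}+O(k^{5.02}).$$
Lemma 3.2 and (5.4) give
$$\limsup_{L\to\infty}\Big(-\frac{\lambda k^2}{L^3}\sum_pf(p/k)\|a_{p,\downarrow}\Psi_L\|^2\Big)\le-\frac{\lambda Zk^5}{(2\pi)^3}\int_{|q|<1}f+O(\lambda^2k^5+k^{5.02}).$$
The two choices $\lambda=\pm k^{1/100}$ yield (1.5). ∎

## 7. Ultraviolet Renormalization

In this section we prove Proposition 5.1. Tile space by equal cubes with side in $[1,2]$, and assume $R<1$. A path *visits* a cube if it spends positive time there.

Write $S_t=\sum_XS_X$, where $S_X$ collects the configurations whose paths visit exactly the set $X$ of cubes. The weight $\Phi$ factorizes over groups of paths that do not interact. So $S_X$ factorizes over the connected components of $X$, where touching cubes count as adjacent.

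Let $A_n$ be the operator on antisymmetric $n$-particle functions whose symbol is the part of $S_X$ with $n$ paths.

**Lemma 7.1.** *For every $\delta>0$ and small enough $R$, every nonempty $X$ satisfies*
$$\sum_n4^n\|A_n\|_{\rm HS}^2\le\delta^{|X|}.$$

*Proof.* We use $\|A_n\|^2_{\rm HS}\le\|A_n\|_{\rm tr}\|A_n\|$.

*Trace norm.* By inclusion and exclusion, $S_X=\sum_{Y\subset X}(-1)^{|X\setminus Y|}S^Y$, where the paths of $S^Y$ stay in $Y$. The symbol $S^Y$ is the product of the symbol of the Dirichlet transfer operator of $Y$ and $\exp(-\langle\bar\psi,e^{\Delta_Y+\mu}\psi\rangle)$.

Since $v\ge0$, the $l$-particle part of either factor has trace norm at most $(C|Y|)^l/l!$. Multiplying symbols amounts to taking the antisymmetrized tensor product, with a binomial factor at most $2^n$. So the $n$-particle part of $S^Y$ has trace norm at most $(C|Y|)^n/n!$, and
$$\|A_n\|_{\rm tr}\le2^{|X|}(C|X|)^n/n!.\tag{7.1}$$

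*Operator norm.* Let $\mathcal E$ be the event that the paths visit exactly $X$, and that each comes within distance $R$ of a path of opposite spin at some time. The weight of $S_X$ is at most $2^n1_{\mathcal E}$ in modulus.

Fix the spins, the starting cubes $\mathbf B=(B_1,\dots,B_n)$ and the final cubes $\mathbf B'$. Let $\mathbb P_{\mathbf B}$ be the law of independent Brownian paths started uniformly in the $B_i$. By Cauchy–Schwarz in path space, the corresponding block of the operator has norm at most
$$C^n\,\mathbb P_{\mathbf B}(\mathcal E)^{1/2}\prod_ie^{-c\operatorname{dist}(B_i,B_i')^2}.$$
Schur's test gives $\|A_n\|\le C^n\sup_{\mathbf B}\mathbb P_{\mathbf B}(\mathcal E)^{1/2}$.

Let $n(\gamma)$ be the number of cubes visited by $\gamma$. It has all exponential moments. Indeed, the probability of $l$ successive unit displacements before time one is at most $e^u(\mathbb Ee^{-uT_1})^l$ for every $u>0$, where $T_1$ is the exit time from a unit ball.

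Call a path *long* if it moves farther than $D$ from its starting point. On $\mathcal E$, the paths of some spin $\sigma$ visit at least $|X|/2$ cubes. There are two cases.

- The long paths visit at least $|X|/4$ cubes. Given $\lambda$, choose $D$ so that $\mathbb E\exp(\lambda n(\gamma)1_{\rm long})\le2$. This case has probability at most $2^ne^{-\lambda|X|/4}$.

- At least $m=\lceil|X|/(CD^3)\rceil$ paths of spin $\sigma$ start in distinct cubes. Fix $m$ such paths, and condition on the paths $\gamma_j$ of the other spin. The chosen paths approach the $\gamma_j$ independently, with probabilities $q_i$.

In the second case $\sum_iq_i\le\sum_jb(\gamma_j)$, where $b(\gamma)$ is the mean volume of the $R$-neighbourhood of the range of $\gamma-\gamma'$, for an independent Brownian path $\gamma'$. This volume has all exponential moments, by the argument above. It decreases to zero almost surely as $R\to0$. For any $\lambda'>0$ and small $R$, therefore,
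$$\mathbb E\prod_iq_i\le\mathbb E\frac{(\sum_jb(\gamma_j))^m}{m!}\le\lambda'^{-m}\,\mathbb E\,e^{\lambda'\sum_jb(\gamma_j)}\le\lambda'^{-m}2^n.$$

Choose $\lambda$ large, and then $\lambda'$. We obtain $\|A_n\|\le C^n\delta_1^{|X|}$, with $\delta_1\to0$ as $R\to0$. Together with (7.1), this bounds the sum by $(C\delta_1)^{|X|}$. ∎

*Proof of Proposition 5.1.* Attach the fields $\psi(t,\cdot)$ and $\bar\psi(t+1,\cdot)$ in a cube $B$ to the *cell* $(t,B)$. Two cells are adjacent if their cubes touch and their times differ by at most one.

The expectation $\mathbb E_1$ couples only $(t,B)$ with $(t\pm1,B)$. Hence $\mathbb E_1\prod_tS_t(\psi+\cdot)$ is the partition function of mutually non-adjacent connected sets $\mathbf X$ of cells. The activities are
$$A_{\mathbf X}(\psi)=\mathbb E_1\prod_tS_{X_t}(\psi+\cdot),$$
where $X_t$ is the section of $\mathbf X$ at time $t$.

Give the Grassmann algebra the Hilbert norm in which the monomials in an orthonormal basis are orthonormal. The symbol of $A_n$ then has norm $\|A_n\|_{\rm HS}$, and the substitution $\psi\mapsto\psi+\psi'$ multiplies this norm by $2^n$. The expectation $\mathbb E_1$ contracts indices that belong to different factors. Cauchy–Schwarz and Lemma 7.1 thus bound the Hilbert norm of $A_{\mathbf X}$ by $\delta^{|\mathbf X|/2}$.

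Another application of Cauchy–Schwarz bounds its $L^1$ norm, with weight $\sqrt h$ per leg, by $(e^{Ch}\delta^{1/2})^{|\mathbf X|}$. Under this norm the even elements form a commutative Banach algebra.

The polymer expansion [13] converges absolutely for activities bounded by a small constant to the power $|\mathbf X|$. It writes the logarithm as $\sum_{\mathbf X}V_{\mathbf X}$, where $\mathbf X$ is connected and $V_{\mathbf X}$ depends only on the activities within $\mathbf X$. For fixed $h$,
$$\sup_{\rm cell}\ \sum_{\mathbf X\ni\,{\rm cell}}e^{|\mathbf X|}\|V_{\mathbf X}\|_{L^1,h}\longrightarrow0\qquad(\delta\to0).$$

By translation invariance, the supremum over a fixed leg equals its average over a cell. For a term with $n$ legs, $(1+|\mathfrak x|)^3\le C2^ne^{|\mathbf X|}$. Taking $h$ large and then $\delta$ small gives the norm bound. Clusters that do not wrap around $\Lambda$ are the same as in infinite volume, so $V_0^\Lambda\to V_0$.

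The expansion is analytic in the fugacities, and its Taylor coefficients do not depend on the tiling. This gives invariance under translations and $O(3)$. Finally, every nonempty configuration contains a minority path, and each minority path contributes $1$ to $\tau$ and carries a factor $e^{\mu_\downarrow}$. So $V_0$ is retarded and has the stated dependence on $\mu_\downarrow$, and the constant term vanishes in infinite volume. ∎

## 8. Polaron Renormalization

In this section we prove Proposition 5.2.

### 8.1. The Induction

We construct real zeros $z_j$ of $\Omega_j(\cdot,0)$, starting from $z_0=1$, and put $r_j=z_j(1+\theta_{j+1}^2/20)$.

For a power series $f(z,p)=\sum_{t\ge0}z^t\int e^{-ip\cdot x}f(t,dx)$ define
$$\|f\|_{\mathcal A_j}=\sum_{t\ge0}r_j^t\int(1+\theta_j|x|)^3\,|f(t,dx)|.$$
This is a Banach algebra norm. We prove by induction that $\Sigma_i$ is such a series, that it is real, radial and without constant term in $z$, and that
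$$\|\Sigma_i\|_{\mathcal A_i}\lesssim\varepsilon\theta_i^{2+\kappa}.\tag{8.1}$$
On the smaller disc $|z|\le r_i':=z_i(1+\theta_{i+1}^2/40)$ this implies
$$|\partial_z^a\partial_p^\alpha\Sigma_i|\lesssim\varepsilon\theta_i^{2+\kappa-2a-|\alpha|}\qquad(a\le2,\ |\alpha|\le3).\tag{8.2}$$
Assume (8.1) for all $i<j$. For $j=0$ only Step 3 is needed. Indeed, at radius $r_0$ the kernel of $g_0^\downarrow$ is supported in $t\ge0$, and both the kernel and the symbol decay rapidly.

**Step 1: the zero.** By (8.2), $\partial_z\Omega_j(z,0)=-1+O(\varepsilon)$ for $|z|\le r_{j-1}'$. Also $\Omega_j(z_{j-1},0)=\Sigma_{j-1}(z_{j-1},0)$. So there is a real zero with
$$|z_j-z_{j-1}|\lesssim\varepsilon\theta_j^{2+\kappa}.\tag{8.3}$$
For small $\varepsilon$ we have $r_j\le r_{j-1}'$.

**Step 2: the covariance.** Put $D_j=1-(z/z_j)e^{-p^2}$ and $B_j=\tilde\chi_j/D_j$. Here $\tilde\chi_j$ is a smooth cutoff equal to one for $\theta_{j+1}\le|p|\le2\theta_j$ and supported in $\theta_{j+1}/2\le|p|\le4\theta_j$. Expanding the geometric series gives
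$$\|B_j\|_{\mathcal A_j}\lesssim\sum_t(r_j/z_j)^te^{-t\theta_{j+1}^2/8}\lesssim\theta_j^{-2}.$$
The identity $(1-z/z_j)B_j=\tilde\chi_j-(z/z_j)(1-e^{-p^2})B_j$ then gives $\|(z-z_j)B_j\|_{\mathcal A_j}\lesssim1$.

The difference $\Omega_j-D_j$ vanishes at $(z_j,0)$. It is the sum of the $\Sigma_i$ with $i<j$ and of $(z_j^{-1}-1)ze^{-p^2}$. The last term obeys the same bounds as $\Sigma_0$. For each of these terms write
$$\Sigma_i(z,p)-\Sigma_i(z_j,0)=\big[\Sigma_i(z,p)-\Sigma_i(z,0)\big]+(z-z_j)\Sigma_i^{[1]}(z).$$
Since $r_j\le r_i'$, the divided difference satisfies $\|\Sigma_i^{[1]}\|_{\mathcal A_j}\lesssim\varepsilon\theta_i^\kappa$.

Multiply the bracket by $\chi(|p|/4\theta_j)$. Because $\Sigma_i$ is even in $x$, the result is an integral of second differences of the kernel of this cutoff. Its norm is therefore
$$\lesssim\sum_tr_j^t\int\big((\theta_j|x|)^2+(\theta_j|x|)^3\big)|\Sigma_i(t,x)|\,dx\lesssim\varepsilon\theta_i^\kappa\theta_j^2 .$$

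Summing over $i$ gives $\|(\Omega_j-D_j)B_j\|_{\mathcal A_j}\lesssim\varepsilon$. Hence the Neumann series for
$$g_j^\downarrow=(\chi_j-\chi_{j+1})\,B_j\big(1+(\Omega_j-D_j)B_j\big)^{-1}$$
converges in $\mathcal A_j$. In particular $g_j^\downarrow$ is supported in $t\ge0$, and $\Omega_j\neq0$ for $|z|\le r_j$ and $\theta_{j+1}\le|p|\le2\theta_j$. For $e^{\mu_\downarrow}\le r_j$ and $|\alpha|\le3$ we obtain
$$\|g_j^\downarrow\|_{\mathcal A_j}\lesssim\theta_j^{-2},\qquad|\partial_p^\alpha g_j^\downarrow|\lesssim\theta_j^{-|\alpha|}(\theta_j^2+|\omega|)^{-1}.$$
Once $\varepsilon$ is small, the constants here depend only on $M$.

Let $E_3(y)=\sum_{n\le3}y^n/n!$. For large $K$, the covariance $2E_3(q\cdot x)g_j^\downarrow$ has the bounds (4.1) for all $q\in\mathbb C^3$ with $|q|\le\theta_j$.

**Step 3: the self-energy.** Fix $e^{\mu_\downarrow}\le r_j$ and carry out the steps $0,\dots,j$. By Section 2.3 all interactions are retarded, so none has a term with $b=0$. Lemmas 2.1 and 4.3 and the choice of $M$ give
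$$\|V_i\|_i\le\varepsilon\theta_i^\kappa\quad(i\le j+1),\qquad\|\tilde\Sigma_j\|_1\lesssim\varepsilon\theta_j^{2+\kappa}.\tag{8.4}$$
By additivity of $\tau$, all kernels depend on $\mu_\downarrow$ only through $e^{\mu_\downarrow\tau}$. So $\tilde\Sigma_j$ is a power series in $z$ without constant term.

The cutoffs in $\mathcal R$ act trivially on the supports of all later covariances. Order by order in the kernels of $V_0$, they therefore do not affect $\tilde\Sigma_j$ for $|p|<2\theta_j$. In particular $\Sigma_j$ is real and radial.

It remains to obtain the spatial moments. Take $e^{\mu_\downarrow}=r_j$ and $|q|\le\theta_j$. Repeat the steps with $E_3(q\cdot\mathfrak x)V_0$ in place of $V_0$, and with the given covariances $E_3(q\cdot x)g_i^\downarrow$ in place of $g_i^\downarrow$. The resulting kernel $\tilde\Sigma_j^q$ is analytic in $q$ and satisfies (8.4).

By additivity of $\mathfrak x$, the kernels $\partial_q^\alpha\tilde\Sigma_j^q|_{q=0}$ and $x^\alpha\tilde\Sigma_j$ have the same symbol on $|p|<2\theta_j$, for $|\alpha|\le3$. Cauchy's estimate bounds the $L^1$ norm of the first by $O(\varepsilon\theta_j^{2+\kappa-|\alpha|})$. Leibniz' rule for $\chi_{j+1}\tilde\Sigma_j$ now gives (8.1) for $i=j$. This completes the induction and proves (i).

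### 8.2. The Polaron Parameters

By (8.3), $z_j$ converges to some $z_*$, and $|z_j-z_*|\lesssim\varepsilon\theta_j^{2+\kappa}$. Define $Z$ and $m^*$ by
$$\frac1Z=z_*\Big(1-\sum_{i\ge0}\partial_z\Sigma_i(z_*,0)\Big),\qquad\frac1{Zm^*}=z_*+\frac16\sum_{i\ge0}\Delta_p\Sigma_i(z_*,0).$$

Let $|z|\le r_J$, $|p|\le2\theta_J$ and $u=\theta_J^2+|z-z_*|$. For $i<J$, expand $\Sigma_i$ at $(z_*,0)$, keeping the terms $1$, $z-z_*$ and $p^2$. By (8.2) the remainder is
$$O\big(\varepsilon\theta_i^\kappa\, u\min(1,\sqrt u/\theta_i)\big).$$
These remainders sum to $O(\varepsilon u^{1+\kappa/2})$. The Taylor terms with $i\ge J$ sum to $O(\varepsilon\theta_J^\kappa u)$, and $1-ze^{-p^2}$ has remainder $O(\theta_J^2u)$. This proves (5.1).

The bounds (5.2) follow from (8.2) and $\nabla_p\Omega_J(z,0)=0$. For $|p|\ge2\theta_J$ we have $\Omega_J=\Omega_i$, where $i<J$ is the first index with $|p|\ge2\theta_{i+1}$. Step 2 shows that this function has no zeros. This proves (ii).

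### 8.3. The Finite Volume Identity

Put $\Gamma_0=C^\downarrow$, and $\Gamma_j=\chi_j/(\Omega_j+Q_\downarrow)$ for $1\le j\le J$. The denominators do not vanish at the antiperiodic frequencies. Indeed, by (8.2) their imaginary parts have the sign of $-\sin\omega$, and they are positive at $\omega=\pi$.

The support assumptions give $\Gamma_0-1=g_0^\downarrow+\chi_1\Gamma_0$, and $\Gamma_j=g_j^\downarrow+\chi_{j+1}\Gamma_j$ for $1\le j<J$. They also give
$$C^\uparrow-1=\sum_{j<J}g_j^\uparrow+u_JC^\uparrow.$$

In (3.1), integrate $g_j$ and then move the periodization of $\tilde\Sigma_j$ into the remaining covariance by (2.1). This turns $\chi_{j+1}\Gamma_j$ into $\Gamma_{j+1}$. It also produces the factor $\prod_{\omega,p}(\Omega_{j+1}+Q_\downarrow)/(\Omega_j+Q_\downarrow)$, and these factors telescope.

The number $J$ is fixed as $\Lambda$ grows. Lemma 2.1 and the boundedness of $\mathcal R$ give $V_j^\Lambda\to V_j$, and show that each constant term is $o(\beta L^3)$. This proves (iii).

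### 8.4. Dependence on the Majority Chemical Potential

Use primes for the objects at $\mu_\uparrow+\delta$, and choose $j$ with $s_{j+1}<|\delta|\le s_j$. Up to scale $j$ both constructions can use the same sectors. The inputs differ as follows.

- By analyticity, $\|V_0-V_0'\|_0\lesssim\varepsilon|\delta|$.
- Differentiating in $\mu_\uparrow$ in Lemma 4.2 shows that $g_i^\uparrow-g_i'^\uparrow$ has the bounds (4.1), multiplied by $O(|\delta|/s_i)$.
- Let $a_i$ be the $L^1$ norm of $\Sigma_i-\Sigma_i'$ at the smaller of the two radii of scale $i$. By Step 2 and the resolvent identity, $g_i^\downarrow-g_i'^\downarrow$ has the bounds (4.1), multiplied by $O(\theta_i^{-2}\sum_{l<i}a_l)$.

The kernel $\Sigma_i$ is an analytic function of these inputs. It obeys (8.4) on a ball of fixed relative size, because we kept a factor two in reserve in each bound. Cauchy's estimate gives
$$a_i\lesssim\varepsilon\theta_i^{2+\kappa}\Big(\frac{|\delta|}{s_i}+\max_{n\le i}\theta_n^{-2}\sum_{l<n}a_l\Big).$$
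The ratio $\theta_i^{2+\kappa}/s_i$ grows geometrically. For small $\varepsilon$, induction therefore yields $a_i\lesssim\varepsilon\theta_i^{2+\kappa}|\delta|/s_i$.

Hence $|\Omega_j-\Omega_j'|\lesssim\theta_j^{2+\kappa}$ on the common disc. Evaluating at the smaller of the two zeros gives $|z_*-z_*'|\lesssim\theta_j^{2+\kappa}\lesssim|\delta|^{5/6}$. Comparing the two expansions (5.1) then gives $|m^*-m^{*\prime}|\lesssim\theta_j^\kappa\lesssim|\delta|^{1/48}$. This proves (iv). ∎

## 9. Infrared Integration

In this section we prove Proposition 5.3, beginning with (5.4).

Choose $J$ so that $\theta=\theta_J$ lies between $Ak$ and $MAk$, where $A$ is a large constant. Put
$$d_\downarrow=\theta^{2.01},\qquad d_\uparrow=\theta^{2.51},\qquad\Delta_\sigma=d_\sigma\chi(\xi_\sigma/d_\sigma).$$
For large $A$ and small $k$ we have $e^{\mu_\downarrow}\le r_J$, and (5.3) applies.

The supports of $\Delta_\uparrow$ and $\Delta_\downarrow$ have measures $O(d_\uparrow)$ and $O(\theta d_\downarrow)$. By Lemma 3.1 the gaps change the pressure by
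$$O(d_\uparrow^2+\theta d_\downarrow^2)=O(\theta^{5.02}).$$
The same lemma, applied to the free gas, shows that $\prod(C^\uparrow)^{-1}$ contributes $\mu_\uparrow^{5/2}/(15\pi^2)+O(\theta^{5.02})$. Two factors of (5.3) remain.

### 9.1. The Minority Determinant

Put $F=\Omega_J+e^\varphi-1$, so that $F(0,p)=e^\varphi$. For $|p|\ge2\theta$ this function has no zeros in $|z|\le e^{\mu_\downarrow}$. By Jensen's formula these momenta contribute nothing.

For $|p|\le2\theta$, let $z_p=e^{\mu_\downarrow+\xi_\downarrow(p)}$ and $D=1-z/z_p$. On the circle $|z|=e^{\mu_\downarrow}$ we have $D=D_{\xi_\downarrow}$. By (5.1),
$$|F-Z^{-1}D|\lesssim\theta^{2.05}+(\varepsilon+\theta^2)|D|.\tag{9.1}$$
On that circle $|D|+\Delta_\downarrow\gtrsim d_\downarrow+|\omega|$, and $\theta^{2.05}\ll d_\downarrow$. Hence
$$|F\bar D+\Delta_\downarrow^2|\asymp|D|^2+d_\downarrow^2 .\tag{9.2}$$

We have $\Omega_J+Q_\downarrow=(F\bar D+\Delta_\downarrow^2)/\bar D$, and $\prod_\omega|D|=1+e^{-\beta\xi_\downarrow}$. The finite volume sums of $\log|\Omega_J+Q_\downarrow|$ therefore converge to the corresponding integral.

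By (5.2), $F(\cdot,p)$ is injective on the disc. By (9.1), any zero lies within $O(\theta^{2.05})$ of $z_p$. If $\xi_\downarrow(p)<-C\theta^{2.05}$, a zero exists, because $F$ changes sign on the real axis. Jensen's formula gives
$$\int\log|e^{-\varphi}F|\,\frac{d\omega}{2\pi}=(-\xi_\downarrow(p))_++O(\theta^{2.05}).$$

It remains to add $\Delta_\downarrow^2/\bar D$ to $F$, on the shell $|\xi_\downarrow|\le2d_\downarrow$. There $|F|\gtrsim|\omega|$ by (5.2). By (9.2), the change in the logarithm of the modulus is $O(d_\downarrow^2/\omega^2)$ for $|\omega|\ge Cd_\downarrow$. For smaller $|\omega|$ it is $O(1+|\log(d_\downarrow/|\omega|)|)$. Its integral over $\omega$ is thus $O(d_\downarrow)$.

After integration over $p$, the minority determinant gives the integral in (5.4), with error $O(\theta^{5.02})$.

### 9.2. The Remaining Minority Modes

We have $\Gamma_J=\chi_J\bar D/(F\bar D+\Delta_\downarrow^2)$. By (5.2) and (9.2), Lemma 4.1 applies with $\vartheta=d_\downarrow$ and $l_i=d_\downarrow/\theta$. This gives
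$$\|\Gamma_J\|_1\lesssim\theta^3d_\downarrow^{-5/2}=\theta^{-2.025},\qquad\int_{\omega,p}|\Gamma_J|\lesssim\theta^3\log\frac1\theta .$$

Apply Lemma 2.1 to the covariance $(0,\Gamma_J)$, with
$$h=(K\theta^{4.1},\theta^{2.99}),\qquad c=(K\theta^{-2.8},C\theta^{-2.025}).$$
Every term of $V_J$ has $b\ge1$, so
$$\|V_J\|_{16h,c}\lesssim\theta^{\kappa-0.025},\qquad N_\downarrow(V_J;16h)\lesssim\theta^{\kappa+2+2.99}=\theta^{5.04}.$$
The constant term is therefore $O(\theta^{5.04})$. Setting the external minority fields to zero leaves a majority interaction $W$ with
$$N_\uparrow(W;h)\lesssim h_\uparrow/c_\uparrow=\theta^{6.9}.\tag{9.3}$$

### 9.3. The Remaining Majority Modes

The covariance $g=u_JC^\uparrow$ is a sum of shell symbols with dyadic scales $s$ between $2d_\uparrow$ and $s_J$. Split them into the pieces of Lemma 4.2.

Write the quadratic part of $W$ as $\langle\bar\psi_\uparrow,w\psi_\uparrow\rangle$. On the support of one piece, $w$ is a sum of boundedly many labelled kernels, each of $L^1$ norm $O(\theta^{2.8})$ by (9.3). On the same support, $g$ is a sum of boundedly many pieces, each of $L^1$ norm $O(1/d_\uparrow)$.

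Since $\theta^{2.8}/d_\uparrow=\theta^{0.29}$, the Neumann series for $g'=g/(1-wg)$ converges piece by piece. The pieces of $g'$ obey the same bounds as those of $g$. Thus
$$\sum_{\ell'}\|\zeta_\ell\, g'\zeta_{\ell'}\|_1\lesssim\frac{\theta^2}{d_\uparrow^2}=\theta^{-3.02},\qquad\int_{\omega,p}\zeta_\ell^2|g'|\lesssim\theta^{4.4}\log\frac1\theta .$$

Move $w$ into the covariance by (2.1). The logarithm of the determinant, per unit volume, is
$$O\Big(\int_{\omega,p}|wg|\Big)=O\Big(\theta^{5.2}\log\frac1\theta\Big).$$

The remaining interaction $W'$ has only terms with $a\ge2$. Lowering the weight to $h_\uparrow'=\theta^{4.35}$ therefore gains a factor $\theta^{0.5}$ in (9.3). With $c'_\uparrow=C\theta^{-3.02}$ we get
$$N_\uparrow(W';16h')\lesssim\theta^{7.4},\qquad\|W'\|_{16h',c'}\lesssim\theta^{7.4-4.35-3.02}=\theta^{0.03}.$$
Lemma 2.1 applies. As $|\mathcal S_J|\lesssim\theta^{-2}$, the last constant term is $O(\theta^{5.4})$.

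In both of these integrations Lemma 2.1 also gives convergence of the finite volume quantities. Adding the contributions proves (5.4).

### 9.4. One Impurity

Now take $\mu_\uparrow=1$, $\varphi=\Delta_\sigma=0$, $r=e^{E_{\rm p}-\eta}$ and $p=\sqrt\eta\,q$. Choose $\theta=\theta_J\asymp\sqrt\eta$ with $|p|<\theta$.

By (5.1), $|\Omega_J|\gtrsim\theta^2+|z-z_*|$ for $|z|\le r$ and momenta in the support of $\chi_J$. So $\Gamma_J=\chi_J/\Omega_J$ is supported in $t\ge0$. At radius $r$, Lemma 4.1 shows that it has the bounds (4.1) up to a constant.

Integrating $\Gamma_J$ gives a retarded interaction $W$ of norm $O(\theta^\kappa)$. Define $\Pi$ by
$$\langle\bar\psi_\downarrow,\Pi\psi_\downarrow\rangle=\mathbb E_{u_J/D_\xi}\sum_aW_{a1},$$
where the expectation is over the majority field. This expression is linear in $W$, so Gram's inequality alone bounds it. Since $\int\zeta_\ell^2|u_J/D_\xi|\lesssim\theta^{4.4}\log(1/\theta)$, we get $\|\Pi\|_1\lesssim\theta^{2+\kappa}$.

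We claim that, as power series,
$$\sum_tz^tG(t,p)=\Gamma_J(z,p)+\Gamma_J(z,p)^2\,\Pi(z,p).\tag{9.4}$$

To see this, take $\beta=L$ and treat $e^{\mu_\downarrow}$ as a formal variable, modulo its $\beta$-th power. The minority two-point function at time $t<\beta$ is then $e^{\mu_\downarrow t}$ times the ratio in (1.1).

The identity (5.3) is algebraic and holds for any $Q_\downarrow$ supported in $\{\chi_J=1\}$. Differentiate it in $Q_\downarrow(\omega,p)$. This expresses the two-point function as $\Gamma_J+\Gamma_J^2\Pi^\Lambda$, where $\Pi^\Lambda$ is the quadratic minority kernel left after all modes have been integrated.

The degree of a term in $e^{\mu_\downarrow}$ is positive and congruent to $\tau$ modulo $\beta$. Terms without minority legs thus have degree at least $\beta$ and drop out. So $\Pi^\Lambda$ is given by the same linear formula as $\Pi$.

Each coefficient of $\Pi^\Lambda$ involves finitely many vertices, and converges as in Lemma 2.1. The covariance $u_J/D_\xi$ enters only through determinants. Its finite volume kernel converges pointwise. Its Gram constants stay bounded as above, because the frequency sum of $|D_\xi|^{-1}$ is $O(\log(2+(|\xi|+1/L)^{-1}))$. This proves (9.4) and the existence of the limit (1.1).

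The right side of (9.4) converges at $z=r$. There (5.1) gives
$$\eta\,\Gamma_J\longrightarrow\frac{Z}{1+q^2/m^*},\qquad \eta\,\Gamma_J^2\Pi=O(\theta^\kappa).$$
This is (1.2). ∎

## References

[1] N. Benedikter, E. L. Giacomelli, A. B. Lauritsen, S. Lill. Mesoscopic observables of the dilute Fermi gas at low energy. arXiv:2602.12067.

[2] R. F. Bishop. On the ground state of an impurity in a dilute Fermi gas. *Ann. Phys.* 78 (1973), 391.

[3] F. Bonetto, V. Mastropietro. Quantum phase transition in an interacting fermionic chain. *Ann. Henri Poincaré* 17 (2016), 459.

[4] X. Chen, J. Wu, Z. Zhang. The second order Huang–Yang formula to the 3D Fermi gas: the Gross–Pitaevskii regime. arXiv preprint, October 2024.

[5] J. Feldman, H. Knörrer, E. Trubowitz. A two dimensional Fermi liquid. Part 1: Overview. *Comm. Math. Phys.* 247 (2004), 1.

[6] J. Feldman, J. Magnen, V. Rivasseau, E. Trubowitz. An infinite volume expansion for many fermion Green's functions. *Helv. Phys. Acta* 65 (1992), 679.

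[7] K. Gawędzki, A. Kupiainen. Gross–Neveu model through convergent perturbation expansions. *Comm. Math. Phys.* 102 (1985), 1.

[8] E. L. Giacomelli, C. Hainzl, P. T. Nam, R. Seiringer. The Huang–Yang formula for the low-density Fermi gas: upper bound. arXiv:2409.17914.

[9] E. L. Giacomelli, C. Hainzl, P. T. Nam, R. Seiringer. The Huang–Yang conjecture for the low-density Fermi gas. arXiv:2505.22340.

[10] J. Ginibre. Reduced density matrices of quantum gases. I. *J. Math. Phys.* 6 (1965), 238.

[11] M. Griesemer, U. Linden. Spectral theory of the Fermi polaron. arXiv:1805.07229.

[12] K. Huang, C. N. Yang. Quantum-mechanical many-body problem with hard-sphere interaction. *Phys. Rev.* 105 (1957), 767.

[13] R. Kotecký, D. Preiss. Cluster expansion for abstract polymer models. *Comm. Math. Phys.* 103 (1986), 491.

[14] L. D. Landau, I. Pomeranchuk. On the motion of foreign particles in helium II. *Dokl. Akad. Nauk SSSR* 59 (1948), 669.

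[15] A. Lesniewski. Effective action for the Yukawa₂ quantum field theory. *Comm. Math. Phys.* 108 (1987), 437.

[16] E. H. Lieb, R. Seiringer, J. P. Solovej. Ground-state energy of the low-density Fermi gas. *Phys. Rev. A* 71 (2005), 053605.

[17] C. Lobo, A. Recati, S. Giorgini, S. Stringari. Normal state of a polarized Fermi gas at unitarity. *Phys. Rev. Lett.* 97 (2006), 200403.

[18] C. Mora, F. Chevy. The normal phase of an imbalanced Fermi gas. *Phys. Rev. Lett.* 104 (2010), 230402.

[19] T. Moser, R. Seiringer. Energy contribution of a point-interacting impurity in a Fermi gas. *Ann. Henri Poincaré* 20 (2019), 1325.

[20] S. Nascimbène, N. Navon, K. Jiang, F. Chevy, C. Salomon. Exploring the thermodynamics of a universal Fermi gas. *Nature* 463 (2010), 1057.

[21] D. W. Robinson. *The Thermodynamic Pressure in Quantum Statistical Mechanics.* Springer, 1971.

[22] D. Ruelle. *Statistical Mechanics: Rigorous Results.* Benjamin, 1969.
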